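\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\bg{\mathbf g}
\def\bR{\mathbf R}
\def\bd{\mathbf D}
\def\bT{\mathbf T}
\def\fm{\mathfrak m}
\def\p{\partial}
\def\les{\lesssim}
\def\ep{\epsilon}
\def\Lb{\underline L}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\cY{\mathcal Y}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\tr{\operatorname{tr}}

\begin{document}
\title[Non-genericity of rotating Kerr final states]{Non-genericity of rotating Kerr final states\\ for Einstein Klein-Gordon equations}
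\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Minkowski space is known to be stable for the Einstein Klein-Gordon equations. In this paper we consider solutions of arbitrary size. We prove that, for every positive mass of the scalar field, the asymptotically flat initial data whose development settles down to a rotating subextremal Kerr black hole form a meagre set. No symmetry, gauge condition or rate of convergence is assumed. Thus Schwarzschild is the only subextremal member of the Kerr family which can be the final state of a generic solution.

The proof shows that the superradiant instability persists along every solution which stays close to a rotating Kerr metric. For data without Killing fields, it can be triggered from the initial slice by a compactly supported deformation.
\end{abstract}
\maketitle

\section{\bf Introduction}

We investigate the final state of large solutions to the Einstein equations with a real scalar field of mass $\fm>0$,
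\[
\bR_{\mu\nu}-\tfrac12\bg_{\mu\nu}\bR=\p_\mu\phi\,\p_\nu\phi-\tfrac12\bg_{\mu\nu}\big(\bg^{\alpha\beta}\p_\alpha\phi\,\p_\beta\phi+\fm^2\phi^2\big).
\]
Together with the equation of the field, they form the Einstein Klein-Gordon system
\begin{equation}\label{ekg}
\bR_{\mu\nu}=\p_\mu\phi\,\p_\nu\phi+\tfrac12\fm^2\phi^2\bg_{\mu\nu},\qquad \Box_\bg\phi=\fm^2\phi .
\end{equation}

Let us recall the Cauchy problem. On a spacelike hypersurface $\Sigma$ with future unit normal $\bT$, a solution induces the metric $\gamma$, the second fundamental form $k=\bd\bT|_{T\Sigma}$ and the functions $\phi$ and $\pi=\bT\phi$. The collection $d=(\gamma,k,\phi,\pi)$ satisfies the constraint equations $\cC(d)=0$, where
\begin{equation}\label{con}
\cC(d)=\Big(R_\gamma-|k|^2+(\tr k)^2-\pi^2-|\nabla\phi|^2-\fm^2\phi^2,\ \ \nabla_jk^{jl}-\nabla^l\tr k-\pi\nabla^l\phi\Big).
\end{equation}
By a \emph{data set} we mean a smooth solution of $\cC(d)=0$ on a connected $3$-manifold. Its \emph{development} is the maximal globally hyperbolic one. We use freely the local theory of \eqref{ekg}, including Cauchy stability on compact sets; see \cite{HE,Rin}.

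For small data the final state is understood. The stability of Minkowski space, proved in vacuum by Christodoulou and Klainerman \cite{CK}, was extended to \eqref{ekg} by Wang \cite{Wang} and LeFloch and Ma \cite{LM} with the hyperboloidal method of \cite{Kl}, and by Ionescu and Pausader \cite{IP}. For large data black holes may form, and the standard expectation is that each of them settles down to a Kerr solution, which in general rotates. In vacuum this is now supported by the nonlinear stability of the Kerr family; see \cite{KS} for small angular momentum and \cite{Hin26,Sz} for the full subextremal range.

A massive field can extract rotational energy from a black hole while remaining bound to it. The resulting superradiant instability of the linear Klein-Gordon equation on Kerr was predicted in \cite{ZE,Det}. Shlapentokh-Rothman \cite{SR} proved it for an open set of masses $\fm$, and Chodosh and Shlapentokh-Rothman \cite{CSR} constructed hairy black holes bifurcating from Kerr at its threshold. These results concern the exact Kerr solution and particular solutions next to it. They do not decide how many solutions of \eqref{ekg} converge to a rotating black hole. Even the nonlinear instability of Kerr would not decide this: for $\dot\vartheta=1-\cos\vartheta$ on the circle, the unstable equilibrium attracts every orbit.

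The goal of this paper is to answer this question. We prove in Theorem \ref{main} that \emph{a Baire generic asymptotically flat solution of \eqref{ekg} does not settle down to any rotating subextremal Kerr black hole}. The data are of arbitrary size, and the initial manifold may be $\mathbb R^3$, so that gravitational collapse is included. We have to destabilize an arbitrary solution, of which we only know that it ends up near Kerr. This raises three issues.

\begin{enumerate}
\item The scalar field of the given solution need not vanish, so the perturbations of the metric and of the field are coupled at the linear level. Moreover the principal part of their equation differs from that on Kerr, with no rate of decay. The evolution operators are therefore not close in norm to those on Kerr, while the growth rate to be detected may be extremely small.
\item The perturbation has to be produced on the initial slice, subject to the constraints, and before an epoch of strong gravity about which nothing is known.
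\item The perturbed solution has to leave the neighborhood of Kerr in every gauge. It may also return there later.
\end{enumerate}

For the first issue we show that high frequency waves on Kerr, including tensorial ones, grow at most polynomially, in a form which survives perturbations of the principal part. The geometric input is the absence of blue-shift along null geodesics, which rests on the red-shift effect \cite{DR}; compare \cite{Sb}. The triangular structure of parallel transport, which we also use, appears at the trapped set in \cite{Hin17}. The mode stability theorem of Andersson, H\"afner and Whiting \cite{AHW} then shows that only the scalar field grows exponentially. Our passage from a high frequency bound to the stability of a spectral gap is in the spirit of Keller and Liverani \cite{KL}.

For the second issue we deform the data on a late slice and evolve them backward. The linearized constraints impose at most sixteen conditions on a compactly supported perturbation of the field, whereas there are infinitely many growing modes. The deformation theory follows \cite{CS,CD}, with the conic solution operators of \cite{MT,IMOT}, and the genericity of data without Killing fields is the analogue of the vacuum result \cite{BCS}. For the third issue we certify the departure from Kerr by scalar invariants along a timelike curve, which starts from one of countably many marked points.

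The main theorem is stated in Section \ref{s2}. Section \ref{s3} provides the growing modes which we need, for the given value of $\fm$. In Section \ref{s4} we prove that the growth persists near Kerr. Section \ref{s5} treats the constraint equations, and the proof is completed in Section \ref{s6}.

\section{\bf Kerr regions and the statement of the main theorem}\label{s2}

\subsection{The Kerr metric}
For $|a|<M$ let $\Delta=r^2-2Mr+a^2$, with roots $r_-<r_+$, and let $\varrho^2=r^2+a^2\cos^2\theta$. In ingoing coordinates $(v,r,\theta,\varphi)$ the Kerr metric $\bg_0=\bg_{M,a}$ is given by
\begin{equation}\label{kerr}
\varrho^2\bg_0^{-1}=\Delta\p_r^2+2\big((r^2+a^2)\p_v+a\p_\varphi\big)\p_r+\p_\theta^2+\Big(a\sin\theta\,\p_v+\frac{\p_\varphi}{\sin\theta}\Big)^2 .
\end{equation}
We set $t=v-f(r)$, where $f'=1$ for $r\le3M$, $f'=(r^2+a^2)/\Delta$ for $r\ge4M$, and $f'$ is interpolated in between by a fixed cutoff function of $r/M$. Thus $t$ is the Boyer--Lindquist time for large $r$. Its level sets are spacelike, because $\varrho^2|dt|^2=\Delta f'^2-2(r^2+a^2)f'+a^2\sin^2\theta$ is negative for both choices of $f'$ and is convex in $f'$ where $\Delta>0$.

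Let $x\in\mathbb R^3$ have the polar coordinates $(r,\theta,\varphi)$. For $r_0\in(r_-,r_+)$ we set
\[
X=\{|x|\ge r_0\},\qquad \cU=[0,\infty)_t\times X .
\]
Norms of tensors refer to their components in the coordinates $(t,x)$. The components of $\bg_0$ differ from the Minkowski values by $O(1/r)$, together with all derivatives, and they depend continuously on $(M,a)$ in $C^6(\cU)$. Since $dr$ is timelike where $\Delta<0$, for every $r_1\in(r_0,r_+)$ there is $c>0$ such that
\begin{equation}\label{out}
dr/dt\le-c\quad\mbox{along causal curves in }\{r_0\le r\le r_1\}.
\end{equation}
This persists for nearby metrics. In particular wave equations on $\cU$ need no boundary condition.

With $W$ the Weyl tensor, we will use the scalar invariant
\[
\cI=\big|W_{\alpha\beta\mu\nu}W^{\alpha\beta\mu\nu}+iW_{\alpha\beta\mu\nu}{}^\star W^{\alpha\beta\mu\nu}\big|,
\]
which equals $48M^2\varrho^{-6}$ for $\bg_0$. We fix $R_0>4M$ such that $\p_t$ and $\p_t-\frac12\frac{x}{r}\cdot\p_x$ are uniformly timelike for $r\ge R_0$. Then we fix $\iota>0$ and $R_1>R_0$ such that, for $\bg_0$,
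\begin{equation}\label{shell}
\cI\ge\iota\ \mbox{ on }\{r_0\le r\le R_0\},\qquad \cI\le\iota/4\ \mbox{ on }\cA:=\{R_1<r<R_1+1\}.
\end{equation}

\subsection{The main theorem}
\begin{definition}\label{def}
A $\delta$-Kerr region with parameters $(M,a,r_0)$ in a development is a time oriented embedding of $\cU$ such that $\{0\}\times X$ is a closed subset of a smooth spacelike Cauchy hypersurface $S$, and
\begin{equation}\label{close}
\|\bg-\bg_{M,a}\|_{C^6(\cU)}+\|\phi\|_{C^6(\cU)}\le\delta .
\end{equation}
The development settles down to $\bg_{M,a}$ if, for some $r_0$, it contains such a region for every $\delta>0$.
\end{definition}

No relation between the embeddings for different $\delta$ is required. The definition covers convergence to $(\bg_{M,a},0)$ as $t\to\infty$, uniformly in $x$, within a single Kerr region with small $\delta$. Indeed, after increasing $r_0$, any later slice can be joined to $S$ inside the black hole by a graph on which $t$ increases with $r$. Such a graph is spacelike by \eqref{out}.

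Let $\Sigma$ be the union of a compact set and finitely many, but at least one, Euclidean ends, and fix $q\in(\frac12,1)$. On the ends we use the norms $\|F\|_{H^s_q}=\sum_{j\le s}\||x|^{q+j-3/2}\p^jF\|_{L^2}$. Let $\cD$ be the space of data sets on $\Sigma$ such that $\gamma_{ij}-\delta_{ij}\in H^s_q$ and $k\in H^s_{q+1}$ for all $s$, and $\phi,\pi$ are Schwartz functions. With the topology given by these norms and by local smooth convergence, $\cD$ is completely metrizable.

\begin{theorem}[Main theorem]\label{main}
Let $\fm>0$. There is a dense $G_\delta$ subset of $\cD$ such that the development of a data set in this subset does not settle down to any Kerr metric with $0<|a|<M$.
\end{theorem}

We will derive this from a result which does not depend on the fall-off conditions or on the choice of topology. We say that a data set \emph{has a symmetry} if its development carries a Killing field $Z\ne0$ with $Z\phi=0$. A topological space $\cD'$ of data sets on a connected manifold $\Sigma$ is \emph{admissible} if the following hold:
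\begin{itemize}
\item with $d$ it contains all data sets which agree with $d$ outside a compact set;
\item its topology is at least as fine as that of $C^\infty_{loc}$;
\item $d_n\to d$ in $\cD'$ whenever $d_n-d\to0$ in $C^\infty$ with supports in a fixed compact set.
\end{itemize}
Examples are $\cD$, its variants with other weights, and the Whitney topology.

\begin{theorem}\label{second}
Let $\fm>0$, $0<|a|<M$ and $r_-<r_0<r_+$. There is $\delta>0$ such that, in every admissible space, the data sets without symmetry whose development contains a $\delta$-Kerr region with parameters $(M,a,r_0)$ form a meagre set.
\end{theorem}

\begin{remark}
Only closeness enters Theorem \ref{second}. It therefore also excludes, for generic data, convergence to a black hole with small hair and persistent small oscillations around a rotating Kerr metric. We do not determine what a generic solution does instead, and we do not treat extremal or multiple black holes as final states.
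\end{remark}

In Sections \ref{s3} and \ref{s4} the parameters $(\fm,M,a,r_0)$ are fixed, and implicit constants may depend on them. By the reflection $\varphi\to-\varphi$ we may assume $a>0$.

\section{\bf Construction of growing modes}\label{s3}

The modes of \cite{SR} have masses close to a threshold value. We need modes for the given mass, and we obtain them from the hydrogen-like bound states of \cite{Det} with large angular momentum.

\begin{proposition}\label{modes}
For every integer $m$ with $am>(r_+^2+a^2)\fm$, the equation $\Box_{\bg_0}\psi=\fm^2\psi$ has a smooth solution $\psi=e^{-i\omega v+im\varphi}Y(\theta)F(r)\not\equiv0$ in $\{r>r_-\}$ with $\Im\omega>0$. On $\{t=0\}$ it decays exponentially as $r\to\infty$, together with all derivatives.
\end{proposition}

Fix $m$ and let $\ell$ be a large integer. Constants in this section are independent of $\ell$. We write $z=\fm^2-\omega^2$, where $|z|\le3M^2\fm^4\ell^{-2}$ and $\omega$ is the root near $\fm$. On functions with azimuthal number $m$, the operator $-\Delta_{\mathbb S^2}+a^2z\cos^2\theta$ has a simple eigenvalue $\lambda(z)=\ell(\ell+1)+O(|z|)$. It is holomorphic in $z$ with bounded derivative, and it is real for real $z$. Let $e^{im\varphi}Y$ be the eigenfunction. By \eqref{kerr} the radial equation is
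\begin{equation}\label{rad}
(\Delta F')'-2iKF'-iK'F=\Lambda F,
\end{equation}
where $K=(r^2+a^2)\omega-am$ and $\Lambda=\fm^2r^2+a^2\omega^2-2am\omega+\lambda$. The indicial roots at $r_+$ are $0$ and $2iK(r_+)/\Delta'(r_+)$, and the latter has small real part. Hence there is a unique solution $F$ which is analytic for $r>r_-$ with $F(r_+)=1$, and it is holomorphic in $z$.

For $r>r_+$ the function $u_+=\sqrt\Delta\,\exp(-i\int_{3M}^rK/\Delta)F$ solves $u''=Vu$, where
\[
V=\frac{\Lambda}{\Delta}-\frac{K^2+M^2-a^2}{\Delta^2}=z+V_0+V_1,\qquad V_0=\frac{\ell(\ell+1)}{\Delta}-\frac{2M\fm^2}{r}.
\]
Expanding in $1/r$ gives $V_1=4Mz/r+O(r^{-2})$. More precisely, for $r\ge3M$,
\begin{equation}\label{V1}
|V_1|\les\ell^{-2}r^{-1}+r^{-2},\qquad|\Im V_1|\les|\Im z|\,r^{-1}.
\end{equation}

\begin{lemma}\label{inner}
Let $I=\int_{r_+}^{3M}(\Delta|F'|^2+\ell^2|F|^2)\,dr$. For large $\ell$ there hold at $r=3M$
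\[
\Re(u_+'\bar u_+)\ge I/2,\qquad\Im(u_+'\bar u_+)=-\Re K(r_+)+O(|\Im\omega|\,I).
\]
\end{lemma}

\begin{proof}
All integrals are over $[r_+,3M]$. Multiplying \eqref{rad} by $2\bar F'$ and taking the real part gives
\[
(\Delta|F'|^2)'+(\Delta'+4\Im K)|F'|^2=\ell(\ell+1)(|F|^2)'+O(|F||F'|).
\]
Here $\Delta'\ge\Delta'(r_+)>0$ and $\Im K=O(\ell^{-2})$. The trace inequality gives $|F(3M)|^2\les\ell^{-1}I$. By integration we obtain $\int|F'|^2\les\ell I$, and hence $\int|F||F'|\les\ell^{-1/2}I$.

Next we multiply \eqref{rad} by $\bar F$. The real part yields $\Re(\Delta F'\bar F)(3M)=(1+O(\ell^{-1/2}))I$. The imaginary part reads
\[
\big(\Im(\Delta F'\bar F)-\Re K\,|F|^2\big)'=O(|\Im\omega|)\,(|F|^2+|F||F'|).
\]
Both claims follow, because $u_+'\bar u_+=\Delta F'\bar F+(\frac12\Delta'-iK)|F|^2$ at $r=3M$.
\end{proof}

Let $H=-\p_r^2+V_0$ on $L^2(3M,\infty)$, with the Neumann boundary condition.

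\begin{lemma}\label{outer}
Let $\Re z>0$ and $0\le\tau\le1$. Suppose that $u\in H^1(3M,\infty)$ solves $u''=(z+V_0+\tau V_1)u$, with $\|u\|_{L^2}=1$ and $\Re(u'\bar u)(3M)\ge0$. Then
\[
\Re(u'\bar u)(3M)\les\ell^{-10},\qquad\|u/r\|_{L^2}\les\ell^{-2},\qquad\operatorname{dist}(-z,\operatorname{spec}H)\les\ell^{-4}.
\]
\end{lemma}

\begin{proof}
We have $\Re(z+V_0+\tau V_1)\ge\ell^2r^{-2}-Cr^{-1}$ and $Cr^{-5}\le\frac14\ell^2r^{-6}+C'\ell^{-10}$. Multiplying the equation by $r^{-4}\bar u$ and integrating by parts, we obtain
\[
\Re(u'\bar u)(3M)+\int_{3M}^\infty\big(r^{-4}|u'|^2+\ell^2r^{-6}|u|^2\big)dr\les\ell^{-10}.
\]
H\"older's inequality gives $\|u/r^j\|_{L^2}\les\ell^{-2j}$ for $j=1,2$, so $\|V_1u\|_{L^2}\les\ell^{-4}$. Let $\chi$ vanish near $3M$ and equal $1$ for $r\ge4M$. Then $\|\chi u\|_{L^2}\ge\frac12$, while $(H+z)\chi u=-\tau\chi V_1u-2\chi'u'-\chi''u$ has norm $O(\ell^{-4})$. Since $H$ is self-adjoint, the last claim follows.
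\end{proof}

\begin{proof}[Proof of Proposition \ref{modes}]
We first locate a gap in the spectrum of $H$. Since $\Delta\le r^2$, we have $H\ge-M^2\fm^4\ell^{-2}$. A test function supported in $[A\ell^2,2A\ell^2]$, with $A$ a large constant, shows that $H$ has an eigenvalue below $-2c_1\ell^{-2}$ for some $c_1>0$. Beyond $r=C\ell^2$ there holds $V_0\ge-\frac12c_1\ell^{-2}$. By Neumann bracketing at this radius, the spectrum below $-\frac12c_1\ell^{-2}$ consists of $O(\ell)$ eigenvalues. Hence there is $z_1\in[c_1\ell^{-2},2c_1\ell^{-2}]$ with $\operatorname{dist}(-z_1,\operatorname{spec}H)\gtrsim\ell^{-3}$. Let $\mathbb D$ be the disc with diameter $[z_1,2M^2\fm^4\ell^{-2}]$. It contains an eigenvalue of $-H$, and its boundary has distance $\gtrsim\ell^{-3}$ from the spectrum of $-H$.

Choose $r_\sharp$ such that $\Re(z+V_0+\tau V_1)\ge z_1/2$ for $r\ge r_\sharp$, $z$ near $\overline{\mathbb D}$ and $\tau\in[0,1]$. By the Lax--Milgram lemma, $u''=(z+V_0+\tau V_1)u$ has a unique solution $u_{z,\tau}\in H^1$ with $u_{z,\tau}(r_\sharp)=1$. It decays exponentially, and it is holomorphic in $z$ and continuous in $\tau$. By Lemma \ref{inner}, $w(z)=(u_+'/u_+)(3M)$ is holomorphic with $\Re w>0$. We set
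\[
D_\tau(z)=u_{z,\tau}'(3M)-\tau w(z)u_{z,\tau}(3M).
\]
Lemma \ref{outer} shows that, for large $\ell$, no $D_\tau$ vanishes on $\p\mathbb D$. Since $D_0$ has a zero in $\mathbb D$, so does $D_1$ by the argument principle. For this $z$ the function $u_+$ is a multiple of $u_{z,1}$, which gives a solution $\psi$ with the stated decay.

It remains to find the sign of $\Im\omega$. Norms are taken in $L^2(3M,\infty)$. By \eqref{V1} and Lemma \ref{outer},
\[
\Im(u_+'\bar u_+)(3M)=-\int_{3M}^\infty\Im V\,|u_+|^2dr=(2\fm+o(1))\Im\omega\,\|u_+\|^2 .
\]
The two lemmas also give $I\les\ell^{-10}\|u_+\|^2$. The second identity in Lemma \ref{inner} thus becomes
\[
(2\fm+o(1))\Im\omega\,\|u_+\|^2=am-(r_+^2+a^2)\Re\omega ,
\]
and the right hand side is positive for large $\ell$.
\end{proof}

\section{\bf Persistence of the growth near Kerr}\label{s4}

\subsection{Null geodesics}
We parametrize null geodesics of $\bg_0$ by $t$. The momentum $\xi$ satisfies $p:=\bg_0^{-1}(\xi,\xi)=0$, and $|\xi|$ denotes its Euclidean length.

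\begin{lemma}\label{geo}
Along any null geodesic in $\mathbb R\times X$ and for $t_1\le t_2$ there holds $|\xi(t_2)|\les|\xi(t_1)|$. The parallel transport of vectors from $t_1$ to $t_2$ has norm
\[
\les(1+t_2-t_1)^2\,|\xi(t_1)|/|\xi(t_2)| .
\]
\end{lemma}

\begin{proof}
In ingoing coordinates, $\xi_v$, $\xi_\varphi$ and
\[
J^2=\xi_v^2+\xi_\theta^2+(a\sin\theta\,\xi_v+\xi_\varphi/\sin\theta)^2
\]
are conserved. For $r\ge R_0$ we have $|\xi|\approx|\xi_v|$, which proves the first claim if $r(t_2)\ge R_0$. For the same reason, in the remaining case we may discard an initial part of the geodesic and assume that $r\le R_0$ throughout. There $|\xi|\approx J+|\xi_r|$.

Suppose that $|\xi_r|\ge AJ$ at some time, with $A$ a large constant. Then $p=0$ forces $|\Delta|\les A^{-1}$, so $r$ is close to $r_+$. Hamilton's equations for $\varrho^2p$ give
\[
\dot\xi_r=-\big(\Delta'+O(A^{-1})\big)\xi_r^2,\qquad\dot t=2\big(r^2+a^2+O(A^{-1})\big)\xi_r .
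\]
Since $\Delta'(r_+)>0$, $|\xi_r|$ is decreasing in $t$ at that time. Hence $|\xi_r(t_2)|\le\max(|\xi_r(t_1)|,AJ)$, which proves the first claim.

Write the affine tangent vector as $EL$, with $\bg_0(L,\bT)=-1$, and set $\Lb=2\bT-L$. Here $\bT$ is the unit normal of the level sets of $t$. Then $E\approx|\xi|$ and $Lt\approx1$. The quantities $LE/E$, $\bd_LL$ and $\bd_L\Lb$ are bounded, because $\bd\bT$ is bounded. Decompose a parallel vector field as $Z=\alpha L+Z^\perp+\underline\alpha\Lb$, with $Z^\perp$ orthogonal to $L$ and $\Lb$. Pairing $Z$ with $EL$, $Z^\perp$ and $\Lb/E$, we obtain
\[
L(E\underline\alpha)=0,\qquad\big|L|Z^\perp|\big|\les|\underline\alpha|,\qquad|L(\alpha/E)|\les\big(|Z^\perp|+|\underline\alpha|\big)/E .
\]
In the last estimate $\alpha$ does not appear on the right, because $\bg_0(EL,\Lb/E)$ is constant. By the first claim, $E(t_2)\les E(t)\les E(t_1)$ for $t\in[t_1,t_2]$. Integrating the three relations in turn gives the second claim.
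\end{proof}

\subsection{The high frequency estimate}
We consider $u=(h,\psi)$, where $h$ is a symmetric $2$-tensor and $\psi$ is a function, and we write $u[t]=(u,\p_tu)(t)$. Let $\cH=H^5(X)\times H^4(X)$ be the space of complex valued Cauchy data, with norm $\|\cdot\|$. The linearization of \eqref{ekg} at $(\bg_0,0)$ in the wave map gauge is
\[
\cL_0u=\big(\mathbf Lh,\ (\Box_{\bg_0}-\fm^2)\psi\big),\qquad(\mathbf Lh)_{\mu\nu}=\bd^\alpha\bd_\alpha h_{\mu\nu}+2\bR_{\mu\alpha\nu\beta}h^{\alpha\beta}.
\]
More generally let $\cL=G^{\alpha\beta}\p_\alpha\p_\beta+B^\alpha\p_\alpha+C$ have smooth real coefficients on $[0,T]\times X$, with $G^{\alpha\beta}$ scalar. We denote by $|\cL-\cL_0|$ the sum, over the differences $c$ of corresponding coefficients, of
\[
\sup_{t,x}\sum_{|\alpha|\le4}\|\p_{t,x}^\alpha c(t)\|_{L^2(B_1(x)\cap X)} .
\]
It controls the $C^2$ norm of $c$. Let $U_\cL(t)$ be the solution operator of $\cL u=0$, and let $U=U_{\cL_0}$. When $|\cL-\cL_0|$ is small, the standard energy estimates and \eqref{out} give
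\begin{equation}\label{en}
\begin{split}
\sum_{|\alpha|\le5}\|\p_{t,x}^\alpha u(t)\|_{L^2}&\les e^{Ct}\|u[0]\|,\\
\|(U_\cL(t)-U(t))v\|_{H^4\times H^3}&\les e^{Ct}|\cL-\cL_0|\,\|v\| .
\end{split}
\end{equation}
They also hold in domains of dependence. By density of smooth data, $U_\cL(t)v\to U(t)v$ in $\cH$ for each fixed $v$ as $|\cL-\cL_0|\to0$.

\begin{proposition}\label{hf}
There is a constant $C_*$ with the following property. Let $T\ge4$ and $|\cL_n-\cL_0|\to0$ on $[0,T]\times X$. If $\|v_n\|\le1$ and $v_n\to0$ weakly in $\cH$, then
\[
\limsup_{n\to\infty}\|U_{\cL_n}(T)v_n\|\le C_*T^4 .
\]
\end{proposition}

\begin{proof}
Implicit constants are independent of $T$. By density we may assume that the $v_n$ are smooth with bounded supports. It suffices to obtain the bound along a subsequence of any given subsequence.

{\bf Step 1: The far region.} We split $v_n$ with a cutoff at radius $R$. For $R$ large depending on $T$, and for large $n$, the solution $u$ generated by the outer part is supported where the coefficients of $\cL_n$ are within $T^{-2}$ of their Minkowski values. Let $\mathcal E$ be the sum of $T^{-2}\|u\|_{L^2}^2$ and the standard energies of $\p_x^\alpha u$, $|\alpha|\le4$, including the mass term of $\psi$. Then $\mathcal E'\les T^{-1}\mathcal E$, so $\|u[T]\|\les T$.

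We may therefore assume that the $v_n$ have a common compact support. Then so do the solutions $u_n$ on $[0,T]\times X$. By \eqref{en} and Rellich's theorem, $u_n$ is bounded in $H^5$ and tends to zero in $H^4$ on this set.

{\bf Step 2: The defect measure.} Let $\mathcal O=(0,T)\times\{r>r_0\}$. Inner products are formed with the volume form of $\bg_0$ and the Euclidean product of components. By \cite{Ger}, along a subsequence there is a measure $\nu$ on $\mathcal O\times\{|\xi|=1\}$, with values in nonnegative Hermitian matrices, such that
\[
\langle Au_n,u_n\rangle\to\int\tr(\sigma_A\,d\nu)
\]
for all classical pseudodifferential operators $A$ of order $10$ with kernel compactly supported in $\mathcal O\times\mathcal O$. Since $\cL_0u_n=(\cL_0-\cL_n)u_n\to0$ in $H^3$, the measure is supported in $\{p=0\}$. By \eqref{en}, $\tr\nu(\{0<t<1\})\les1$.

We have $\cL_0=\Box+2\bg_0^{\alpha\beta}\Gamma_\alpha\p_\beta+(\mbox{order zero})$, where $\Box$ acts on components and $\Gamma_\alpha$ are the connection matrices. Set $\Gamma=2\bg_0^{\alpha\beta}\xi_\beta\Gamma_\alpha$, and let $H_p$ be the Hamilton field of $p$. For a Hermitian matrix function $b(t,x,\xi)$,
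\[
\bd_Hb:=H_pb-\Gamma^*b-b\Gamma
\]
is the covariant derivative along $H_p$ of $b$, regarded as a Hermitian form. We claim that
\begin{equation}\label{inv}
\int\tr(\bd_Hb\,d\nu)=0
\end{equation}
whenever $b$ is smooth, homogeneous of degree $9$, and compactly supported in $(t,x)\in\mathcal O$.

To see this, let $Q=(\sum_\alpha\p_\alpha^2)^2$ and $A=Q^*A_1Q$, where $A_1$ is self-adjoint of order one with principal symbol $b/|\xi|^8$. The operator $A\cL_0-\cL_0^*A$ has order $10$ and principal symbol $-i\bd_Hb$. So \eqref{inv} amounts to $\Im\langle\cL_0u_n,Au_n\rangle\to0$.

The functions $w_n=Qu_n$ are bounded in $H^1$. Let $c_n^{\alpha\beta}$ be the principal coefficients of $\cL_0-\cL_n$, and let $D_n$ be the scalar, formally self-adjoint operator $\operatorname{div}_{\bg_0}(c_n\,d\,\cdot)$. By the Leibniz rule and the Sobolev product estimates,
\[
Q\cL_0u_n=Q(\cL_0-\cL_n)u_n=D_nw_n+o_{L^2}(1).
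\]
Consequently
\[
2i\Im\langle\cL_0u_n,Au_n\rangle=\langle[A_1,D_n]w_n,w_n\rangle+o(1).
\]
By Calder\'on's commutator estimate $\|[A_1,c]\|_{L^2\to L^2}\le C_{A_1}\|c\|_{C^1}$ (see \cite{CM}), the norm of $[A_1,D_n]:H^1\to H^{-1}$ is $O(\|c_n\|_{C^1})$. This tends to zero, and \eqref{inv} is proved.

{\bf Step 3: The test symbol.} By \eqref{out} there is $r_1>r_0$ such that, for $t'\in[T-2,T-1]$, the slice $\{T\}\times X$ lies in the domain of dependence of $\{t'\}\times\{r\ge r_1\}$. Choose $\chi\in C_c^\infty(\mathcal O)$ with $0\le\chi\le1$, supported in $\{t>T-3\}$, and equal to $1$ on the part of the supports of the $u_n$ in $[T-2,T-1]\times\{r\ge r_1\}$. Averaging the energy estimate over $t'$ gives
\begin{equation}\label{top}
\limsup\|u_n[T]\|^2\les\int\chi\,d\tr\nu .
\end{equation}

On $\{p=0\}$ we have $|H_pt|\approx|\xi|$. There we define
\[
b_0(t,x,\xi)=\int_t^T\Big(\chi\,\frac{|\xi|^{10}}{H_pt}\Big)(t')\,\cP_{t,t'}^*\cP_{t,t'}\,dt' .
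\]
The integral runs along the null geodesic through $(t,x,\xi)$ as long as it stays in $\mathcal O$, and $\cP_{t,t'}$ is the parallel transport of $(h,\psi)$ from $t$ to $t'$. Then $\bd_Hb_0=-\chi|\xi|^{10}\mathrm{Id}$. By \eqref{out} and the finite speed of light, $b_0$ is smooth and vanishes for $x$ outside a compact subset of $\{r>r_0\}$. Since $h$ has two indices, Lemma \ref{geo} gives
\[
|\xi(t')|^9\|\cP_{t,t'}\|^2\les T^8|\xi(t')|^5|\xi(t)|^4\les T^8|\xi(t)|^9 .
\]
Hence $|b_0|\les T^8|\xi|^9$. Let $\vartheta(t)$ vanish near $0$ and equal $1$ for $t\ge1$. We apply \eqref{inv} to a smooth extension of $\vartheta b_0$ off $\{p=0\}$, and obtain
\[
\int\chi\,d\tr\nu=\int\vartheta'(H_pt)\tr(b_0\,d\nu)\les T^8 .
\]
Together with \eqref{top} this completes the proof.
\end{proof}

\subsection{The unstable subspace}
With $\cL_n=\cL_0$, Proposition \ref{hf} shows that the essential norm of $U(T)$ on the Hilbert space $\cH$ is at most $C_*T^4$. So the semigroup $U$ has essential growth bound at most zero. By \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}, the spectrum of its generator in any half plane $\{\Re\ge\beta\}$, $\beta>0$, consists of finitely many poles of finite multiplicity, and $U$ has growth bound less than $\beta$ on the complementary spectral subspace.

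We take the modes of Proposition \ref{modes} for $17$ different values of $m$. We fix $\beta>0$ below their growth rates, such that there is no eigenvalue with real part $\beta$. Let $\Pi_+$ be the spectral projection for $\{\Re>\beta\}$, let $E_+$ be its range, and let $\Pi_-=1-\Pi_+$. These projections preserve real data, and $17\le\dim E_+<\infty$. For some $\beta'\in(0,\beta)$ there hold
\begin{equation}\label{dich}
\|U(t)\Pi_+v\|\gtrsim e^{\beta t}\|\Pi_+v\|,\qquad\|U(t)\Pi_-v\|\les e^{\beta't}\|v\| .
\end{equation}

We need the following form of mode stability. Let $t_*=t+f_*(r)$ be equal to $v$ for $r\le3M$ and to the Boyer--Lindquist retarded time for large $r$.

\begin{theorem}[{Andersson, H\"afner and Whiting \cite[Section 7]{AHW}}]\label{ahw}
Let $|a|<M$ and $\Im\sigma>0$. For every stationary symmetric tensor $F\in C_c^\infty(X)$ there is a stationary $h$, whose derivatives up to order $6$ lie in a polynomially weighted $L^2(X)$, such that $\mathbf L(e^{-i\sigma t_*}h)=e^{-i\sigma t_*}F$.
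\end{theorem}

This is contained in the invertibility of $e^{i\sigma t_*}\mathbf Le^{-i\sigma t_*}$ on weighted b-Sobolev spaces of high order, which is proved in \cite{AHW} for $\Im\sigma\ge0$, $\sigma\ne0$. Here and below, functions in $C_c^\infty(X)$ need not vanish at $r=r_0$.

\begin{lemma}\label{Eplus}
\begin{enumerate}
\item $\Pi_+$ annihilates all data with $\psi[0]=0$, and $h[0]=0$ for every element of $E_+$.
\item $\Pi_+$ annihilates all data supported in $\{r\le r_+\}$.
\item There is $c_0>0$ such that $\sup_{[0,1]\times\cA}|\psi|\ge c_0\|v\|$ for the solution with data $v\in E_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The generator is the direct sum of a tensorial part $\mathscr A$ and a scalar part. Let $\Im\sigma>0$. Solving $(\mathscr A+i\sigma)v=v'$ for $v'\in C_c^\infty(X)$ reduces, after elimination of the second component of $v$, to the equation in Theorem \ref{ahw}. Since $e^{-i\sigma t_*}$ decays exponentially in $r$ at fixed $t$, the solution $v$ lies in $H^6\times H^5$, hence in the domain of $\mathscr A$. So $\mathscr A+i\sigma$ has dense range. This is impossible if $-i\sigma$ is a pole of finite multiplicity. Hence $\mathscr A$ has no spectrum in the open right half plane.

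(2) If $v$ is supported in $\{r\le r_1\}$ with $r_1<r_+$, then $U(t)v=0$ for large $t$ by \eqref{out}. Thus $\Pi_+v=0$ by \eqref{dich}. The general case follows by approximating $v$ by its radial translates.

(3) Since $\dim E_+<\infty$, it suffices to show that the subspace $E_0\subset E_+$ on which the supremum vanishes is trivial. The map $t\mapsto U(t)|_{E_+}$ is analytic, so $E_0$ is invariant under $U(t)$. It is also invariant under rotations in $\varphi$. If $E_0\ne0$, it contains a joint eigenvector, with $\psi=e^{-i\omega v}\tilde\psi$, where $\tilde\psi$ is stationary and has a fixed azimuthal number. By \eqref{kerr}, $\tilde\psi$ solves an equation with analytic coefficients and principal part $\Delta\p_r^2+\Delta_{\mathbb S^2}$. This equation is elliptic for $r>r_+$. Since $\tilde\psi$ vanishes on $\cA$, it vanishes for $r>r_+$. By (2) the eigenvector is zero, which is a contradiction.
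\end{proof}

\begin{proposition}\label{cone}
For $\Theta\ge2$ and $0<\kappa\le1$ there are $T\ge4$ and $\eta>0$ with the following property. If $|\cL-\cL_0|\le\eta$ on $[0,T]\times X$ and $\|v\|\le\Theta\|\Pi_+v\|$, then $v'=U_\cL(T)v$ satisfies
\[
\|\Pi_+v'\|\ge2\|\Pi_+v\|,\qquad\|\Pi_-v'\|\le\kappa\|\Pi_+v'\| .
\]
In particular $\|v'\|\le\Theta\|\Pi_+v'\|$.
\end{proposition}

\begin{proof}
Suppose that for a given $T$ no $\eta$ works. Then there are counterexamples $(\cL_n,v_n)$ with $|\cL_n-\cL_0|\to0$ and $\|\Pi_+v_n\|=1$. We may assume that $v_n\to v$ weakly, so $\|v\|\le\Theta$ and $\|\Pi_+v\|=1$. Write
\[
v_n'=U_{\cL_n}(T)v+U_{\cL_n}(T)(v_n-v).
\]
The first term converges to $U(T)v$ in $\cH$. The second converges weakly to zero by \eqref{en}, and its norm is at most $2\Theta C_*T^4+o(1)$ by Proposition \ref{hf}. Since $\Pi_+$ has finite rank, \eqref{dich} gives
\[
\lim\|\Pi_+v_n'\|\gtrsim e^{\beta T},\qquad\limsup\|\Pi_-v_n'\|\les\Theta(e^{\beta'T}+T^4).
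\]
For $T$ large this is a contradiction.
\end{proof}

\subsection{The nonlinear equation}
Let $(\bar\bg,\bar\phi)$ be a smooth solution of \eqref{ekg}. We write a second solution as $(\bg,\phi)=(\bar\bg+h,\bar\phi+\psi)$ and use the wave map gauge relative to $\bar\bg$. With
\[
\Upsilon_\mu=\bg_{\mu\nu}\bg^{\alpha\beta}\big(\Gamma(\bg)^\nu_{\alpha\beta}-\Gamma(\bar\bg)^\nu_{\alpha\beta}\big),
\]
the reduced equations are
\begin{equation}\label{red}
\bR_{\mu\nu}-\bd_{(\mu}\Upsilon_{\nu)}=\p_\mu\phi\,\p_\nu\phi+\tfrac12\fm^2\phi^2\bg_{\mu\nu},\qquad\Box_\bg\phi=\fm^2\phi .
\end{equation}
If the constraints and $\Upsilon=0$ hold initially, then $\Upsilon$ vanishes identically and \eqref{ekg} holds.

\begin{proposition}\label{exit}
For $\Theta\ge2$ the following holds for all sufficiently small $\delta>0$. Let $(\bar\bg,\bar\phi)$ satisfy \eqref{close} on $\cU$. Let $v\in C_c^\infty(X)$ be real and sufficiently small in $\cH$, with $0<\|v\|\le\Theta\|\Pi_+v\|$. Then the solution of \eqref{red} with $u[0]=v$ exists and is smooth on $[0,T_v]\times X$, where $T_v\to\infty$ as $\|v\|\to0$, and
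\begin{enumerate}
\item on $[0,T_v]\times\cA$ the vector field $\p_t$ is uniformly timelike for $\bg$, and $\cI(\bg)<\iota/2$;
\item $|\phi|\ge2\delta$ at some point of $[T_v-1,T_v]\times\cA$.
\end{enumerate}
\end{proposition}

\begin{proof}
Subtracting the equations of the background, we write \eqref{red} as $\bg^{\alpha\beta}\p_\alpha\p_\beta u+\mathcal F=0$. Here $\mathcal F$ is a smooth function of $(u,\p u)$ and of the $2$-jet of $(\bar\bg,\bar\phi)$, and it vanishes at $(u,\p u)=0$. By Taylor's formula $u$ solves a linear equation $\cL_uu=0$. The coefficients of $\cL_u$ are smooth functions of the same variables, and they reduce to those of $\cL_0$ when $(\bar\bg,\bar\phi,u)=(\bg_0,0,0)$. Higher time derivatives of $u$ are expressed by the equation. So on any time interval on which $u$ is small, \eqref{close} and the Moser estimates give
\begin{equation}\label{coef}
|\cL_u-\cL_0|\les\delta+\sup_t\|u[t]\| .
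\end{equation}
The solution stays smooth and can be continued as long as $\|u[t]\|$ is small.

We choose the constants in the following order. First we take $\kappa$ small compared with $c_0$. Then we take $T$ and $\eta$ from Proposition \ref{cone}, and we decrease $\eta$ so that it is also small compared with $c_0$. By \eqref{en} and \eqref{coef} there is $\ep_0>0$ such that, for small $\delta$, data of norm at most $\ep_0$ at any time give rise to a solution for a further time $T+1$, whose norm grows at most by a factor $C_T$ and which satisfies $|\cL_u-\cL_0|\le\eta$. By \eqref{shell} and Sobolev embedding, (1) holds for such solutions if $\ep_0$ and $\delta$ are small. Finally we require $\delta\le c_0\ep_0/12$.

Let $\|v\|<\ep_0$ and $v_j=u[jT]$. By Proposition \ref{cone}, $\|\Pi_+v_j\|$ at least doubles at each step as long as $\|v_j\|\le\ep_0$. Hence there is a first $j\ge1$ with $\|v_j\|>\ep_0$, and we set $T_v=jT+1$. Since $\|v_j\|\le C_T^j\|v\|$, we have $T_v\to\infty$ as $\|v\|\to0$. Moreover $\|\Pi_-v_j\|\le\kappa\|\Pi_+v_j\|$, so $\|\Pi_+v_j\|\ge\ep_0/2$.

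On $[jT,T_v]$ we compare $u$ with the solution of $\cL_0$ with data $\Pi_+v_j$. By \eqref{en} and Lemma \ref{Eplus}(3), with $C$ independent of $T$,
\[
\sup_{[jT,T_v]\times\cA}|\psi|\ge(c_0-C\kappa-C\eta)\|\Pi_+v_j\|>c_0\ep_0/4\ge3\delta .
\]
Since $|\bar\phi|\le\delta$, this proves (2).
\end{proof}

\section{\bf Deformation of the initial data}\label{s5}

Let $d$ be a data set on a manifold $S$. We write the linearization of \eqref{con} at $d$ as $P=P^g+P^s$, where $P^g$ acts on $(\dot\gamma,\dot k)$ and $P^s$ acts on $(\dot\phi,\dot\pi)$. The leading part of $P^g$ is
\begin{equation}\label{lead}
\Big(\nabla_i\nabla_j\big(\dot\gamma^{ij}-\gamma^{ij}\tr\dot\gamma\big),\ \ \nabla_j\big(\dot k^{jl}-\gamma^{jl}\tr\dot k\big)\Big).
\end{equation}
The other terms are of order at most one in $\dot\gamma$ and of order zero in $\dot k$.

Let $\zeta=(N,Y)$ consist of a function and a $1$-form. The equation $(P^g)^*\zeta=0$ expresses $\nabla^2N$ in terms of $(\zeta,\nabla\zeta)$, and $\nabla_{(i}Y_{j)}$ in terms of $N$. By differentiating the latter we obtain a closed system
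\begin{equation}\label{ft}
\nabla^2\zeta=A_1\cdot\nabla\zeta+A_0\cdot\zeta ,
\end{equation}
whose coefficients depend continuously on $d$ and vanish for the Minkowski data. Thus distributional solutions are smooth. On a connected set they are determined by their $1$-jet at one point, so they form a space of dimension at most $16$. The $\dot\pi$-component of $P^*\zeta=0$ reads
\begin{equation}\label{pi}
2N\pi+Y\cdot\nabla\phi=0 .
\end{equation}
It is classical that, on any spacelike Cauchy hypersurface, the solutions of $P^*\zeta=0$ are, up to normalization, the lapses and shifts of the Killing fields of the development which annihilate $\phi$; see \cite{Mon}, and \cite{Racz} for matter fields. So $d$ has no symmetry if and only if $\ker P^*=0$ on one, or equivalently on every, such hypersurface.

\subsection{Compactly supported deformations}
Let $\Omega\subset S$ be connected, open and relatively compact, with smooth boundary. We denote by $H^s_\Omega$ the $H^s$ sections supported in $\overline\Omega$. Let $\cB_\Omega$ be the space of variations $(\dot\gamma,\dot k,\dot\phi,\dot\pi)\in H^5_\Omega\times H^4_\Omega\times H^5_\Omega\times H^4_\Omega$, and let $\cB^g_\Omega$ consist of its first two factors.

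\begin{lemma}\label{par}
The operator $P^g:\cB^g_\Omega\to H^3_\Omega$ has closed range of codimension at most $16$. If $\ker P^*=0$ on $\Omega$, there is a pseudodifferential operator $\cS$, of order $-2$ in the $\dot\gamma$-component, of order $-1$ in the $\dot k$-component and smoothing in the others, which preserves the property of being supported in $\overline\Omega$, such that $P\cS-1$ has order $-1$ and $P\cS$ is invertible on $H^s_\Omega$ for all integers $s\ge2$.
\end{lemma}

\begin{proof}
We use the conic kernels of \cite{MT}. Let $\mathscr C\subset\mathbb R^3$ be a closed convex circular cone. Let $\varkappa\in C^\infty(\mathbb S^2)$ be supported in $\mathscr C$ with integral $1$, and set $\mathcal K^{ij}(x)=\varkappa(x/|x|)x^ix^j/|x|^3$. Integration in polar coordinates shows that $\p_i\p_j\mathcal K^{ij}$ is the Dirac mass. Convolution with $\mathcal K^{ij}$ is a pseudodifferential operator of order $-2$. For $F=(F^0,F^l)$ in a coordinate chart we define
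\begin{equation}\label{conic}
\begin{gathered}
\Phi^{ij}=\mathcal K^{ij}*F^0,\qquad\Xi^{jl}=\p_i\big(\mathcal K^{ij}*F^l+\mathcal K^{il}*F^j-\mathcal K^{jl}*F^i\big),\\
\dot\gamma=\Phi-\tfrac12\gamma\tr\Phi,\qquad\dot k=\Xi-\tfrac12\gamma\tr\Xi .
\end{gathered}
\end{equation}
Then $\p_i\p_j\Phi^{ij}=F^0$ and $\p_j\Xi^{jl}=F^l$. By \eqref{lead}, $P^g(\dot\gamma,\dot k)$ equals $F$ up to an operator of order $-1$ applied to $F$.

We cover $\overline\Omega$ by small charts. In those which meet $\p\Omega$ we choose a narrow cone pointing into $\Omega$. Patching the operators \eqref{conic} with a partition of unity gives an operator $\cS_0$ which preserves support in $\overline\Omega$ and satisfies $P^g\cS_0=1+\mathcal R$, with $\mathcal R$ of order $-1$. On each $H^s_\Omega$ the operator $1+\mathcal R$ is Fredholm of index zero, and its kernel consists of smooth sections.

It follows that $P^g$ and $P$ have closed ranges of finite codimension in $H^3_\Omega$. Their annihilators consist of distributions on $\Omega$ in the kernels of the adjoints. By \eqref{ft} this proves the first claim, and it shows that $P$ is onto if $\ker P^*=0$. In this case we choose $w_1,\dots,w_n\in C_c^\infty(\Omega)$ such that the $Pw_i$ form a basis of a complement to the range of $1+\mathcal R$. Let $e_1,\dots,e_n$ be an $L^2$-orthonormal basis of the kernel of $1+\mathcal R$, and set $\cS=\cS_0+\sum\langle\cdot,e_i\rangle w_i$. Then $P\cS$ is injective on $H^3_\Omega$. On every $H^s_\Omega$ it has index zero and smooth kernel, so it is invertible.
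\end{proof}

\begin{proposition}\label{curve}
Let $\ker P^*=0$ on $\Omega$. The smooth elements are dense in $\ker P\subset\cB_\Omega$. For each smooth $\dot d$ in this kernel and small $\ep$ there are data sets $d^\ep$, equal to $d$ outside $\overline\Omega$, such that $d^\ep=d+\ep\dot d+O(\ep^2)$ in every $C^j$.
\end{proposition}

\begin{proof}
The bounded projection $1-\cS(P\cS)^{-1}P$ of $\cB_\Omega$ onto $\ker P$ preserves smoothness. This gives the first claim.

We write $\cC(d+w)=Pw+\cN(x,\mathsf Jw)$. Here $\mathsf Jw$ collects the derivatives of the components of $w$ which occur in \eqref{con}, and $\cN$ is smooth and vanishes to second order at $\mathsf Jw=0$. We look for $w=\ep\dot d+\cS F$, so that the equation becomes
\[
P\cS F=-\cN(x,\ep\mathsf J\dot d+\mathsf J\cS F).
\]
The operator $\mathsf J\cS$ has order zero and $H^3$ is an algebra. The contraction principle therefore gives a solution with $\|F\|_{H^3_\Omega}\les\ep^2$.

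Suppose that $F=O(\ep^2)$ in $H^{3+j}$. Let $\mathbf Z$ be a product of $j+1$ covariant derivatives along smooth vector fields. We apply $\mathbf Z$ to the equation and commute it with $P\cS$ and $\mathsf J\cS$. All terms in which $\mathbf Z$ does not fall entirely on $F$ are $O(\ep^2)$ in $H^3$, and so is $(P\cS-1)\mathbf ZF$. Hence
\[
\big(1+\cN'(x,\mathsf Jw)\,\mathsf J\cS\big)\mathbf ZF=O(\ep^2)\quad\mbox{in }H^3_\Omega .
\]
Since $\cN'(x,\mathsf Jw)=O(\ep)$ in $H^3$, the operator on the left is invertible on both $H^2_\Omega$ and $H^3_\Omega$ for $|\ep|$ below a bound independent of $j$. As $\mathbf ZF\in H^2_\Omega$, we conclude that $F=O(\ep^2)$ in $H^{4+j}$. The proposition follows by induction.
\end{proof}

\subsection{Data with symmetries}
\begin{proposition}\label{nosym}
The data sets with a symmetry form a closed nowhere dense subset of $\cD$.
\end{proposition}

\begin{proof}
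If $d_n\to d$ and $\zeta_n\in\ker P_{d_n}^*$ have $1$-jets of unit length at a fixed point, then by \eqref{ft} a subsequence converges to a nonzero element of $\ker P_d^*$. So the set is closed.

Let $d\in\cD$. We work in one end, with $x_n=ne_1$ and a cutoff $\chi\in C_c^\infty(\mathbb R^3)$ equal to $1$ on the unit ball. Let $\phi_*(x)=e^{x^1}+e^{x^2}+e^{x^3}$ and $\pi_*=1$, and set
\[
(\phi_n,\pi_n)=\big(1-\chi(\cdot-x_n)\big)(\phi,\pi)+e^{-n}(\chi\phi_*,\chi\pi_*)(\cdot-x_n).
\]
These converge to $(\phi,\pi)$ in the Schwartz topology. We restore the constraints by a variation $w_n$ of $(\gamma,k)$ supported in the cone $Re_1+\mathscr C$, where $\mathscr C$ has axis $e_1$ and $R$ is large and fixed.

Let $\cS_e$ be the operator \eqref{conic} for the Euclidean metric. It is an exact right inverse of the flat linearized constraint operator $P_e$, and it preserves support in the cone. On sections with such support it maps $H^s_{q+2}$ to $H^{s+2}_q\times H^{s+1}_{q+1}$, with norm independent of $R$. Indeed, since $0<q<1$, Schur's test shows that the kernel $|x|^{q-3/2}|x-y|^{-1}|y|^{-q-1/2}$ is bounded on $L^2$, and the derivatives are estimated by rescaling on dyadic annuli.

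With $w_n=\cS_eF_n$ the constraints read $F_n=-\cN_n(\cS_eF_n)$, where
\[
\cN_n(w)=\cC\big((\gamma,k)+w,\phi_n,\pi_n\big)-P_ew .
\]
For large $n$, $\cN_n(0)$ is supported in the cone, and it tends to zero in every $H^s_{q+2}$. On a small ball of $H^3_{q+2}$ the map $\cN_n\circ\cS_e$ has Lipschitz constant less than $\frac12$ if $R$ is large, because the data tend to the flat ones at infinity. We obtain solutions $F_n\to0$ in $H^3_{q+2}$. The commutator of $x^i\p_j$ with a convolution by a homogeneous kernel is a convolution by a kernel of the same homogeneity, supported in the same cone. So the induction in the proof of Proposition \ref{curve}, carried out with the vector fields $x^i\p_j$, shows that $F_n\to0$ in every $H^s_{q+2}$. Thus we have data sets $d_n\to d$ in $\cD$.

Suppose that infinitely many $d_n$ have a symmetry $\zeta_n$. We normalize its $1$-jet at $x_n$ and translate $x_n$ to the origin. On the unit ball the translated data converge smoothly to the Minkowski data. By \eqref{ft} a subsequence of $\zeta_n$ converges to a nonzero pair $(N,Y)$ of affine functions. Dividing \eqref{pi} by $e^{-n}$ and passing to the limit, we get $2N+\sum_iY_ie^{x^i}=0$ on the unit ball. This forces $(N,Y)=0$, a contradiction. So $d_n$ has no symmetry for large $n$.
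\end{proof}

\section{\bf Proof of the main theorem}\label{s6}

We first fix a space of perturbations of the scalar field. By Lemma \ref{Eplus}(1) and density, $\Pi_+$ maps the real scalar data in $C_c^\infty(X)$ onto the real elements of $E_+$. By Lemma \ref{Eplus}(2), cutting off near $r=r_0$ does not change the image. Hence there are a spherical shell $\Omega_0$, with compact closure in $\{r>r_0\}$, and a $17$-dimensional space $\cY$ of real scalar data in $C_c^\infty(\Omega_0)$ on which $\Pi_+$ is injective. We fix $\Theta\ge2$ such that
\begin{equation}\label{Y}
\|y\|\le\tfrac13\Theta\|\Pi_+y\|\qquad\mbox{for }y\in\cY .
\end{equation}
These choices depend only on $(\fm,M,a,r_0)$.

Consider a development $(\bar\bg,\bar\phi)$ with a $\delta$-Kerr region, and let $d_S$ be the data induced on the Cauchy hypersurface $S$ of Definition \ref{def}. To a nearby data set on $S$ we assign Cauchy data for \eqref{red} in the usual way. We keep the unit normal $\bT$ of $S$ unchanged, and we determine the normal derivative of $h$ from the second fundamental form and from $\Upsilon=0$. For a variation $\dot d$ of $d_S$, let $v(\dot d)\in\cH$ be the linearization of these Cauchy data, restricted to $X$. Its scalar part is determined by $\psi=\dot\phi$ and $\bT\psi=\dot\pi$. Its tensorial part has norm $\les\|\dot\gamma\|_{H^5(X)}+\|\dot k\|_{H^4(X)}$.

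\begin{proposition}\label{trigger}
Let $\delta$ be sufficiently small, depending only on $(\fm,M,a,r_0)$. If $d_S$ has no symmetry, there are data sets $d_S^\ep$ on $S$, equal to $d_S$ outside a fixed compact set and converging smoothly to $d_S$ as $\ep\to0$, whose Cauchy data $v^\ep\in\cH$ satisfy $0<\|v^\ep\|\le\Theta\|\Pi_+v^\ep\|$ for small $\ep\ne0$.
\end{proposition}

\begin{proof}
Let $P_0$ and $P$ be the linearized constraint operators of the Kerr data and of $d_S$. By Lemma \ref{par} there is a space $\mathcal Z\subset H^3_{\Omega_0}$ of dimension at most $16$ such that $(w,\mathfrak z)\mapsto P^g_0w+\mathfrak z$ maps $\cB^g_{\Omega_0}\oplus\mathcal Z$ onto $H^3_{\Omega_0}$. By \eqref{close}, $P^g-P_0^g=O(\delta)$ in the operator norm. So for small $\delta$ the corresponding map for $P^g$ has a linear right inverse with uniformly bounded norm. Also $P^s=O(\delta)$, because $P^s_0=0$.

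For $y\in\cY$ let $\dot y=(\dot\phi,\dot\pi)$ be the variation with $v(\dot y)=y$. We obtain $w(y)$ and $\mathfrak z(y)$, linear in $y$, such that
\[
P^gw(y)+\mathfrak z(y)=-P^s\dot y,\qquad\|w(y)\|_{\cB^g_{\Omega_0}}\les\delta\|y\| .
\]
Since $\dim\cY>\dim\mathcal Z$, there is $y\ne0$ with $\mathfrak z(y)=0$. Then $\dot d=(w(y),\dot y)$, extended by zero to $S$, solves $P\dot d=0$. By Lemma \ref{Eplus}(1), $\Pi_+v(\dot d)=\Pi_+y$. For small $\delta$, \eqref{Y} therefore gives
\begin{equation}\label{strict}
0<\|v(\dot d)\|<\Theta\|\Pi_+v(\dot d)\| .
\end{equation}

We exhaust $S$ by connected smooth domains containing $\overline{\Omega_0}$. By \eqref{ft} the kernels of $P^*$ on these domains form a decreasing sequence of finite dimensional spaces, whose intersection is the kernel on $S$. Hence $\ker P^*=0$ on one of them, say $\Omega$. By Proposition \ref{curve} we may replace $\dot d$ by a smooth element of $\ker P\subset\cB_\Omega$ which still satisfies \eqref{strict}, and integrate it to a family $d_S^\ep$. Then $v^\ep=\ep v(\dot d)+O(\ep^2)$ in $\cH$, and the claim follows.
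\end{proof}

Note that the constants in the nonlinear deformation depend on the solution, but $\delta$ does not.

\begin{proof}[Proof of Theorem \ref{second}]
Let $\cD'$ be admissible. We fix $\delta$ so small that Propositions \ref{exit} and \ref{trigger} apply. We also require that, in every $\delta$-Kerr region, $t$ is a time function, $\cI>\iota/2$ for $r\le R_0$, and $\p_t-\frac12\frac xr\cdot\p_x$ is timelike for $r\ge R_0$.

{\bf Step 1: Marked points.} Let $\{(x_i,\tau_i)\}$ be a countable dense subset of $\Sigma\times\mathbb R$. For $d\in\cD'$ let $q_i(d)=\exp_{x_i}(\tau_i\bT)$ in the development of $d$, whenever this point is defined. Every point of a development is joined to $\Sigma$ by a maximizing normal geodesic, and the normal exponential map is continuous on its open domain. Hence the marked points are dense in each development.

Let $F_i$ be the set of $d\in\cD'$ without symmetry whose development has a $\delta$-Kerr region with $q_i(d)\in(0,\infty)\times\cA$. The set in the theorem is $\bigcup_iF_i$.

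Let $O_i$ be the set of $d\in\cD'$ for which $q_i(d)$ is defined and is the starting point of a compact future directed timelike curve, along which $\cI<\iota/2$, and at whose endpoint $|\phi|>\delta$. By Cauchy stability $O_i$ is open. We will show that $F_i\subset\overline{O_i}\setminus O_i$. The boundary of an open set is nowhere dense, so this proves the theorem.

{\bf Step 2: $F_i$ and $O_i$ are disjoint.} Suppose that $d$ lies in both sets. Let $\mathbf c$ be the timelike curve, with endpoint $\mathbf p$. Consider the maximal initial segment of $\mathbf c$ in the interior of the Kerr region. On it $t$ increases, and $r>R_0$ because $\cI<\iota/2$. From a point $(t,x)$ of this segment, the past directed integral curve of $\p_t-\frac12\frac xr\cdot\p_x$ reaches $\{0\}\times X$ at radius $|x|+t/2$. The point reached belongs to the compact set $J^-(\mathbf p)\cap S$, and $\{0\}\times X$ is closed in $S$. So $t$ and $|x|$ are bounded on the segment, which therefore stays in a compact subset of the interior of the region. It follows that the whole curve lies in the region. Then $|\phi(\mathbf p)|\le\delta$, a contradiction.

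{\bf Step 3: $F_i\subset\overline{O_i}$.} Let $d\in F_i$, with development $(\bar\bg,\bar\phi)$. Take the data sets $d_S^\ep$ of Proposition \ref{trigger}, and let $\mathscr K\subset S$ be a compact set outside which they equal $d_S$. We solve \eqref{red} with the corresponding Cauchy data, in both time directions. The solution $u^\ep$ vanishes outside $J(\mathscr K)=J^+(\mathscr K)\cup J^-(\mathscr K)$. By Cauchy stability it exists on any given compact subset of the development for small $\ep$, and it tends to zero there in $C^\infty$.

The part of $J(\mathscr K)$ between $S$ and $\Sigma$ is compact. So for small $\ep$ we obtain a solution of \eqref{ekg} for which both $S$ and $\Sigma$ are spacelike Cauchy hypersurfaces. It induces data sets $d^\ep$ on $\Sigma$ which equal $d$ outside the compact set $J(\mathscr K)\cap\Sigma$ and converge smoothly to $d$. Thus $d^\ep\to d$ in $\cD'$, and $d^\ep$ and $d^\ep_S$ have the same development. Applying Cauchy stability along the geodesic which defines $q_i(d)$, we also see that $q_i(d^\ep)$ is defined and converges to $q_i(d)\in(0,\infty)\times\cA$ in the coordinates of the Kerr region.

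By Proposition \ref{exit}, the solution $u^\ep$ extends to $[0,T_\ep]\times X$, with $T_\ep\to\infty$. The part with $r>r_0$ is a globally hyperbolic development of a subset of $S$, so it is contained in the development of $d^\ep$. There is a point $\mathbf p\in[T_\ep-1,T_\ep]\times\cA$ with $|\phi(\mathbf p)|\ge2\delta$. On $[0,T_\ep]\times\cA$ we have $\cI<\iota/2$, and $\p_t$ is uniformly timelike. Since $\cA$ is connected and $T_\ep\to\infty$, for small $\ep$ we can join $q_i(d^\ep)$ to $\mathbf p$ by a timelike curve in this set, moving slowly in $x$. Hence $d^\ep\in O_i$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In Definition \ref{def} we may always increase $r_0$, so we may assume that it is rational. For a fixed $r_0$, the pairs $(M,a)$ with $0<|a|<M$ and $r_-<r_0<r_+$ form an open subset of the plane. To each such pair, Theorem \ref{second} assigns a number $\delta(M,a)>0$. The sets
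\[
\big\{(M',a'):\ \|\bg_{M',a'}-\bg_{M,a}\|_{C^6(\cU)}<\tfrac12\delta(M,a)\big\}
\]
are open and cover this subset. We select a countable subcover, with centers $(M_j,a_j)$.

A development which settles down to a rotating subextremal Kerr metric then contains a $\delta(M_j,a_j)$-Kerr region with parameters $(M_j,a_j,r_0)$, for some rational $r_0$ and some $j$. By Theorem \ref{second} and Proposition \ref{nosym}, the data sets with such a development lie in a countable union of nowhere dense subsets of $\cD$. By Baire's theorem the complement of this union contains a dense $G_\delta$ set.
\end{proof}

\end{document}
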